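\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Stable solutions in dimension three]{Stable solutions of semilinear elliptic equations\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every real-analytic nonlinearity $f$, all bounded stable solutions of $-\Delta u=f(u)$ in $\R^3$ are one-dimensional. The same holds for a large class of $C^1$ nonlinearities, whose potentials may have any number of arbitrarily degenerate wells. This settles Dancer's conjecture in dimension $3$ for these nonlinearities. The main tool is a one-sided form of the geometric Poincar\'e inequality, which decouples neighboring transition layers without any expansion of their interaction.
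\end{abstract}
\maketitle
\tableofcontents

\section*{Notation}

We consider bounded solutions $u\in C^2(\R^3)$ of
\begin{equation}\label{PDE}
-\Delta u=f(u),
\end{equation}
with $f\in C^1(\R)$. They belong to $W^{3,p}_{\rm loc}$ for all $p<\infty$ and have bounded $C^{2,\alpha}$ norm. We call $u$ stable if
\begin{equation}\label{STA}
Q(\xi):=\int|\nabla\xi|^2-f'(u)\xi^2\ge0
\end{equation}
for all compactly supported Lipschitz $\xi$. We call $u$ one-dimensional if $u(x)=g(x\cdot e)$ for some unit vector $e$.

We write $x=(x',x_3)$. Balls of $\R^3$ are denoted by $B_s(x)$ and discs of $\R^2$ by $D_s(x')$, the center being omitted when it is the origin. The mean value over $D_s$ is $\langle\,\cdot\,\rangle_s$. Unless otherwise stated, the constants $C,c>0$ depend only on $f$ and $u$.

We set
$$\rho=|\nabla u|,\qquad \nu=\frac{\nabla u}{\rho},\qquad \A^2=|D^2u|^2-|\nabla\rho|^2=\rho^2|\nabla\nu|^2,$$
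with $\A=0$ on $\{\rho=0\}$. Thus $\A\ge\rho|\II|$, where $\II$ is the second fundamental form of the level sets. Bochner's formula gives
\begin{equation}\label{BOC}
\Delta\rho+f'(u)\rho\ge\A^2/\rho
\end{equation}
in the sense of distributions, with equality on $\{\rho>0\}$. The choice $\xi=\rho\phi$ in \eqref{STA} then gives the geometric Poincar\'e inequality of \cite{SZ,FSV}:
\begin{equation}\label{GF}
\int\A^2\phi^2\le\int\rho^2|\nabla\phi|^2.
\end{equation}

We denote by $W$ a primitive of $-f$, and by $P=W(u)-\rho^2/2$ the function studied by Modica \cite{Mo}. Since $\nabla P=\rho^2\big((\div\nu)\nu-\nabla_\nu\nu\big)$,
\begin{equation}\label{DP}
|\nabla P|\le2\rho\A .
\end{equation}

Some integrations by parts involve Lipschitz functions of $\nu$, always multiplied by a factor that is $O(\rho)$. They are justified by inserting $\min\{1,(\rho/t-1)^+\}$ and letting $t\to0$.

\section{Main results}

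Dancer \cite{Dan} conjectured that in low dimensions the bounded stable solutions of \eqref{PDE} are one-dimensional, whatever the nonlinearity. We prove the following:

\begin{theorem}\label{T1}
Let $f$ be real-analytic. Then every bounded stable solution of \eqref{PDE} in $\R^3$ is either constant, or one-dimensional and strictly monotone.
\end{theorem}

Analyticity is used only at the zeros of $f$. The general statement is this:

\begin{theorem}\label{T2}
Let $f\in C^1(\R)$ have isolated zeros. Suppose that, whenever $f(b)=f'(b)=0$, there is $\kappa>0$ such that
\begin{equation}\label{HYP}
\frac{(t-b)f'(t)}{f(t)}\ge1+\kappa\qquad\mbox{for all $t$ near $b$ with $(t-b)f(t)>0$.}
\end{equation}
Then the conclusion of Theorem \ref{T1} holds.
\end{theorem}

Condition \eqref{HYP} holds at every degenerate zero of finite order. It is void at the local minima of $W$, which may therefore be flat to infinite order. Nothing is assumed on the number of these minima or on their depths. Boundedness cannot be dropped, as the harmonic function $x_1x_2$ shows.

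As a consequence, we get a three-dimensional counterpart of the flatness theorem for surfaces in \cite{FSV}:

\begin{theorem}\label{T3}
Let $M$ be a complete, connected Riemannian $3$-manifold with vanishing Ricci curvature, and let $f$ be as in Theorem \ref{T1} or \ref{T2}. Then the level sets of any nonconstant, bounded, stable solution of $-\Delta_gu=f(u)$ are totally geodesic.
\end{theorem}

In the plane, Dancer's conjecture holds for all $f$. It follows from \eqref{GF} and parabolicity; see \cite{AAC,FScV,FSV}. In dimension $8$ it fails \cite{PW}. In between, the results for general $f$ known to us are of Liouville type. They cover $f\ge0$ up to dimension $10$ \cite{DF}, and nonlinearities without nonconstant one-dimensional stable solutions, under a nondegeneracy condition at the zeros \cite{LWWW}; see also \cite{HZZ}.

For the Allen--Cahn nonlinearity $f(u)=u-u^3$, the three-dimensional case was settled recently in \cite{CFFFS} and, independently, in \cite{LLWWWW}. The preprint \cite{OAI} treats that equation up to dimension $7$. The proof in \cite{CFFFS} rests on the estimates of Wang and Wei \cite{WW}, which describe the interaction of the layers by a Toda system.

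Such a description is not available here. At a degenerate well the layers do not decay exponentially, and the linearized operator has no spectral gap. With three or more wells, neighboring layers may have the same orientation. Moreover, the relevant wells need not minimize $W$ on the range of $u$, so Modica's inequality gives no sign information. We use none of these tools, and so we also obtain a new proof for the Allen--Cahn equation.

Our starting point is the idea of \cite{FSV}: test stability with a subsolution given by Bochner's formula, and conclude by parabolicity. We apply it to a convex function of $\nabla u$ which equals $|\nabla u|$ on one layer and vanishes on the neighboring layers of opposite orientation (Theorem \ref{SZ}). Parabolicity is then needed only along the layers, which are surfaces.

Several other ideas are borrowed. The final scheme, which isolates a cluster of bad balls and uses an intrinsic cutoff around it, comes from \cite{CFFS,CFFFS}. So does Lemma \ref{CLU}. The comparison of area with curvature goes back to Pogorelov \cite{Pog}. Cutting a directional derivative along its nodal set is a classical device, used for layers in \cite{WW0}.

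The paper is organized as follows. In \S~\ref{S2} we describe $u$ where $\A$ is small, and in \S~\ref{S3} we prove the one-sided inequality. In \S~\ref{S4} we obtain two flatness properties of the layers. In \S~\ref{S5} we build test functions which follow the layers, and in \S~\ref{S6} we use them to bound the area growth. The proofs are completed in \S~\ref{S7}--\ref{S8}.

\section{Preliminary results}\label{S2}

From now on, $f$ is as in Theorem \ref{T2} and $u$ is a bounded stable solution.

We call \emph{wells} the zeros $b\in[\inf u,\sup u]$ of $f$ with $f'(b)\le0$. There are finitely many of them. Let $\OO$ be the set of one-dimensional stable solutions $g(x\cdot e)$ with values in $[\inf u,\sup u]$. It is compact in $C^2_{\rm loc}$.

Each such $g$ is stable on $\R$. Testing with $(g')^\pm$ times a wide cutoff shows that $(g')^\pm$ solve the linearized equation. So $g$ is a well, or a strictly monotone \emph{connection} between two wells $b<b'$. In the second case $W>W(b)=W(b')$ on $(b,b')$, and $(g')^2=2(W(g)-W(b))$.

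The wells thus split into disjoint maximal \emph{ladders} $b_0<\dots<b_m$, with $m\ge0$, in which consecutive wells are connected. Accordingly, $\OO$ splits into finitely many disjoint compact sets. When a ladder is given, we normalize $W(b_0)=0$ and put
$$t_i=\frac{b_{i-1}+b_i}2,\qquad \sigma_i=\int_{b_{i-1}}^{b_i}\sqrt{2W}.$$

We note that
\begin{equation}\label{CPT}
\int_{B_1(x_k)}\A^2\to0\quad\Longrightarrow\quad u(x_k+\cdot)\ \mbox{ approaches $\OO$ in $C^2_{\rm loc}$.}
\end{equation}
Indeed, any limit is stable. In $B_1$ it is constant, or its gradient has constant direction on some open set. In both cases two independent directional derivatives vanish on an open set, hence everywhere by unique continuation.

We define the \emph{bad set}
$$X_\delta=\Big\{x:\ \int_{B_1(x)}\A^2\ge\delta\Big\}.$$
Let $\varepsilon=10^{-6}$. Fix $\tau>0$ so small that, for each well $b$, the interval $[b-\tau,b+\tau]$ contains no other zero of $f$ and no $t_i$ of the ladder of $b$. We also require that \eqref{HYP} hold on this interval.

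By \eqref{CPT}, we can fix $L$ large and then $\delta_0$ small, so that the following holds. Each component of $\CC=\R^3\setminus X_{\delta_0}$ has a ladder. For $x$ in that component, $u$ is as close as we wish in $C^2(B_{10L}(x))$ to an element of $\OO$ with that ladder. In particular $b_0-\tau<u<b_m+\tau$ and $|P|\le\frac14\min_iW(t_i)$ there. The surface
$$\Sigma=\{x\in\CC:\ u(x)\in\{t_1,\dots,t_m\}\},$$
defined componentwise, has these properties:
\begin{itemize}
\item if $y\in\Sigma$, then $\rho\ge c$ and $|\nu-\nu(y)|\le\varepsilon$ in $B_{5L}(y)$, and $\Sigma\cap B_{5L}(y)$ lies in a single graph;
\item if $B_L(x)\subset\CC\setminus\Sigma$, then $|u(x)-b_i|<\tau$ for some $i$.
\end{itemize}
We call $\{\dist(\cdot,\Sigma)\le L\}$ the \emph{core}.

If $y\in\Sigma$ and $\nu(y)=e_3$, the quotients $u_i/u_3$ solve $\div(u_3^2\nabla(u_i/u_3))=0$ near $y$. By Schauder estimates, $\Sigma$ is of class $C^3$, as is any regular piece of a level set, and
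\begin{equation}\label{UNIT}
|\nabla\nu(y)|^2\le C\int_{B_1(y)}\A^2\qquad\mbox{for }y\in\Sigma.
\end{equation}

The next lemma replaces exponential decay.

\begin{lemma}\label{TAIL}
{\rm(i)} If $b$ is a well and $|u-b|<\tau$ in $B_{2s}(x)$, then $\int_{B_s(x)}\rho^2\le Cs$.

{\rm(ii)} If $B_{2s}(x)\subset\CC$, then
$$\int_{B_s(x)}|\nabla(W(u)^-)|\le Cs\sup_{B_{2s}(x)}\dist(u,[b_0,b_m])^2.$$

{\rm(iii)} Let $w$ be locally a Lipschitz function of $(x,\nu(x))$, with $|\nabla w|\le A_1+A_2|\nabla\nu|$. Suppose that $w$ vanishes on the core and has compact support, at distance more than $L$ from $X_{\delta_0}$, in components of $\CC$ with $m\ge1$. Then
$$\int\rho^2w^2\le C\int_{\{w\ne0\}}A_1^2+A_2|w|\A .$$
\end{lemma}

\begin{proof}
Suppose first that the well $b$ is not a local maximum of $W$. This is always so when $m\ge1$. Let $b^*$ be the minimum point of $W$ on $[b-\tau,b+\tau]$. On this interval
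\begin{equation}\label{STAR}
(t-b^*)W'(t)\ge0.
\end{equation}
Hence, where $|u-b|<\tau$,
$$\div\big((u-b^*)w^2\nabla u\big)\ge\rho^2w^2-C|w|(\rho A_1+A_2\A).$$
Integrating, we get (iii). Taking a standard cutoff for $w$, we get (i) for such wells.

Suppose next that $f>0$ on $(b,b+\tau)$ and $u<b+\tau$ in $B_{2s}(x)$. Let $v=(u-b)^+$ and let $\eta$ be a cutoff. By \eqref{STA} and \eqref{PDE},
$$\int f'(u)v^2\eta^2\le\int|\nabla(v\eta)|^2=\int v^2|\nabla\eta|^2+vf(u)\eta^2.$$
By \eqref{HYP}, it follows that $\int_{B_s(x)}|\nabla v|^2+vf(u)\le Cs\sup v^2$. The symmetric estimate holds if $f<0$ on $(b-\tau,b)$. This proves (i) at local maxima.

It also proves (ii). Indeed, $W(u)$ can be negative only on such a side of $b_0$ or $b_m$, and there $|\nabla W(u)|\le C(|\nabla v|^2+v|f(u)|)$.
\end{proof}

\section{A geometric inequality}\label{S3}

For a unit vector $e$, we set
$$\gamma_e=\Big(\frac14+\frac34\max\big\{\nu\cdot v:\ |v|=1,\ |v-e|\le\tfrac14\big\}\Big)^+.$$
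This is a Lipschitz function of $\nu$ with values in $[0,1]$. It equals $1$ if $|\nu-e|\le\frac14$, it vanishes if $|\nu+e|\le\frac14$, and $\gamma_e+\gamma_{-e}\ge\frac14$. We put $\mu_e=1$ where $|\nu-e|<\frac14$, and $\mu_e=\gamma_e/4$ elsewhere.

\begin{theorem}\label{SZ}
For every compactly supported Lipschitz function $\eta$,
\begin{equation}\label{ONE}
Q(\rho\gamma_e\eta)+\int\mu_e\A^2\eta^2\le\int\rho^2\gamma_e^2|\nabla\eta|^2.
\end{equation}
The same holds with $1$ in place of $\gamma_e$ and $\mu_e$.
\end{theorem}

\begin{proof}
We have $\rho\gamma_e=w^+$, where $w=\frac14\rho+\frac34\max_v\partial_vu$. A maximum of solutions of the linearized equation is a subsolution. So, by \eqref{BOC}, $\Delta w+f'(u)w$ is a measure $\mathfrak m\ge\A^2/(4\rho)$. On the open set $\{\rho>0,\ |\nu-e|<\frac14\}$ we have $w=\rho$ and $\mathfrak m=\A^2/\rho$. Testing with $w^+\eta^2$ gives
$$Q(w^+\eta)=\int(w^+)^2|\nabla\eta|^2-\int w^+\eta^2\,d\mathfrak m,$$
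and \eqref{ONE} follows. For the last claim, take $w=\rho$.
\end{proof}

We say that $y\in\Sigma$ is \emph{$R$-regular} if $B_R(y)\subset\CC$ and $|\nu\times\nu(y)|\le\varepsilon$ on $\Sigma\cap B_R(y)$. In that case we take coordinates with $y=0$ and $\nu(y)=e=e_3$. Every point of $\Sigma\cap B_{R/2}$ then lies on a graph $x_3=h(x')$ over $D_{R/2}$, contained in $\Sigma$, with $|\nabla h|\le2\varepsilon$.

We call these graphs \emph{sheets}. They are disjoint, hence ordered. A sheet is \emph{upward} or \emph{downward} according as $\nu$ is close to $e$ or to $-e$ on it. The downward sheets divide $B_{R/2}$ into regions, which we call \emph{upward cells}. The sheets inside a cell form its \emph{block}, which may be empty. Downward cells and their blocks are defined symmetrically.

In an upward block the levels $t_i$ are consecutive and increase with height. So a block has at most $m$ sheets. Since $\gamma_e=0$ near the downward sheets, \eqref{ONE} remains true if $\eta$ is multiplied by the characteristic function $1_E$ of an upward cell, and no boundary term appears.

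\begin{lemma}\label{CELL}
Let $0$ be $R$-regular, with $R$ large, and let $E$ be a cell. If $x\in B_{R/8}$, $1\le s\le R/16$ and $0\le\ell\le s$, then
\begin{gather}
\int_{E\cap B_s(x)\cap\{\dist(\cdot,\Sigma)\ge\ell\}}\rho^2\le\frac{Cs^2}{1+\ell},\label{MASS}\\
\int_{E\cap B_s(x)}\A^2\le\frac C{\log(R/s)}.\label{LOG}
\end{gather}
\end{lemma}

\begin{proof}
The points of $\Sigma$ nearest to points of $E\cap B_{R/4}$ lie on at most $m+2$ sheets. So, for $4L\le t\le s$, the part of $E\cap B_s(x)$ at distance between $t$ and $2t$ from $\Sigma$ is covered by $C(s/t)^2$ balls of radius $t/10$. Each contributes at most $Ct$, by Lemma \ref{TAIL}(i). Likewise, the part at distance more than $s$ contributes at most $Cs$. Summing over dyadic $t$, and using $\rho\le C$ near $\Sigma$, we get \eqref{MASS}, in fact for $s\le R/8$.

Now apply \eqref{ONE} in $E$ and in the at most $m+1$ cells of opposite orientation that meet it. Use the logarithmic cutoff between the radii $s$ and $R/8$. Since $Q\ge0$ and $\mu_e+\mu_{-e}\ge\frac1{16}$, we obtain \eqref{LOG}.
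\end{proof}

By \eqref{LOG} with $s=1$ and \eqref{CPT},
\begin{equation}\label{1D}
\mbox{$u(x+\cdot)$ approaches $\OO$ as $R\to\infty$, uniformly in $x\in B_{R/8}$.}
\end{equation}

\section{Flatness lemmata}\label{S4}

In this section $0$ is $R$-regular, $E$ is the upward cell containing it, and $h$ is the sheet through $0$. We denote by $h_i$ the sheet of the block of $E$ with level $t_i$. We put $\mathbf a(p)=p/\sqrt{1+|p|^2}$, so that $\nu'=-\mathbf a(\nabla h_i)$ on the sheet $h_i$.

Let $\beta$ be a Lipschitz cutoff with values in $[0,1]$ and with compact support on vertical lines. We define
$$\chi=\gamma_e\,\beta\,1_E,\qquad q(x')=\int\chi\,u_3\nabla'u\,dx_3,\qquad \Pi(x')=\int\chi\,\partial_3P\,dx_3.$$
Equation \eqref{PDE} gives $\div'(u_3\nabla'u)=\partial_3(P+|\nabla'u|^2)$. Hence we have the balance of forces
\begin{equation}\label{BAL}
|\div q-\Pi|\le2\int\rho^2|\nabla\chi|\,dx_3.
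\end{equation}

By \eqref{UNIT} and \eqref{LOG}, the sheets are bounded in $W^{2,2}$ after rescaling. This just fails to control the oscillation of their normals. The missing information is that $\nabla\Pi$ is integrable, as in Stein's borderline differentiability theorem \cite{St}.

\begin{lemma}\label{C1}
For every $\theta>0$ there is $\lambda>0$ such that, if $R\ge1/\lambda$, then $|\nabla h-\nabla h(0)|\le\theta$ in $D_{\lambda R}$.
\end{lemma}

\begin{proof}
Let $S\le R/200$ be large, and let $I=\int_{E\cap B_{10S}}\A^2$. By \eqref{LOG}, $I\le C/\log(R/S)$. We claim that, for every $T\ge10^3$,
\begin{equation}\label{DRIFT}
|\nabla h(0)-\langle\nabla h\rangle_S|\le C\big(\sqrt I\,\log T+T^{-1/5}\big).
\end{equation}
The proof applies equally to any center $x'\in D_S$, and the means over $D_S$ and $D_S(x')$ differ by at most $C|x'|/S$. So the lemma follows from \eqref{DRIFT}, by choosing first $T$, then $S/R$, and then $\lambda$.

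\smallskip
\emph{Step 1: the cutoff.} Take $\beta=\beta_0(x_3/(1+|x'|))$, where $\beta_0=1$ on $[-1,1]$ and $\beta_0=0$ outside $[-2,2]$. Let $l_i=L+|h_i(0)|$ and $1\le s\le S$. Note that $\int_{E\cap B_{10s}}\A\le Cs^{3/2}$.

We apply Lemma \ref{TAIL}(iii) in $E$, with $w$ the product of a cutoff at scale $s$ and a function of $\nu$ vanishing near $\pm e$. It shows that the integral of $\rho^2$ over $E\cap B_{5s}\cap\{\nabla\gamma_e\ne0\}$ is at most $Cs^{3/2}$.

The same bound holds for the integral of $\rho^2\gamma_e^2$ over $E\cap\{\nabla\beta\ne0,\ s/2\le|x'|\le s\}$, provided $s\ge100L$ and $s\notin[l_i/100,100l_i]$ for all $i$. Indeed, this set then has distance at least $cs$ from the block, and we can take for $w$ a cutoff times $\gamma_e$. For the boundedly many remaining dyadic scales we use \eqref{MASS}. We obtain
\begin{equation}\label{CHI}
\int_{|x'|<S}\rho^2|\nabla\chi|^2\le C,\qquad
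\int_{|x'|<s}\rho^2|\nabla\chi|\le Cs^{3/4}+C\sum_{l_i\le100s}l_i.
\end{equation}

\smallskip
\emph{Step 2: the force.} Let $P_+(x')=P(x',h(x'))+\int_{h(x')}^\infty\chi\,\partial_3P\,dx_3$. Since $\chi=1$ on the sheet $h$,
$$\nabla P_+=\int_{h}^\infty\big(\partial_3P\,\nabla'\chi-\partial_3\chi\,\nabla'P\big)\,dx_3.$$
The same formula holds for $\nabla\Pi$, with the integral taken over the whole line. By \eqref{DP}, \eqref{CHI} and \eqref{MASS},
$$\int_{D_S}|\nabla P_+|+|\nabla\Pi|+\frac{|\Pi|}S\le C\sqrt I.$$
Set $\bar P=\langle P_+\rangle_S$. Hardy's inequality in $W^{1,1}(D_S)$ gives
\begin{equation}\label{HAR}
\int_{D_S}\frac{|\Pi|+|P_+-\bar P|}{|x'|}\le C\sqrt I.
\end{equation}

\smallskip
\emph{Step 3: the flux.} For $x'\in D_s$, let $J$ be the vertical segment over $x'$ in $E\cap\{|x_3|\le2+2s\}$. Put
$$\alpha=\int_J\A,\qquad\varphi=\int_J\rho,\qquad\alpha'=\sup_J|P-\bar P|\le C\alpha+|P_+-\bar P|.$$
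Then $\langle\alpha^2\rangle_s\le C/s$ and, by \eqref{HAR}, $\langle\alpha'\rangle_s\le Cs^{-1/2}$. Splitting $J$ dyadically according to the distance from $\Sigma$, and using \eqref{MASS}, we get $\langle\varphi^2\rangle_s\le C\log^2(2s)$.

Let $F(t)=\sqrt{2(W(t)-\bar P-\alpha')^+}$. On $J$ we have $F(u)\le\rho\le F(u)+2\sqrt{\alpha'}$. Therefore
$$q=\int_J\chi\nu'\rho\,u_3=\int_J\chi\nu'F(u)u_3+O(\varphi\sqrt{\alpha'}).$$
The sheets cut $J$ into intervals. On each of them, outside the core, $u$ is within $\tau$ of a single well $b$. On such an interval we write $F(u)u_3=\partial_3\int_{b^*}^uF$. This primitive is $O(\rho)$: in the core because $\rho\ge c$, and outside it by \eqref{STAR}. Integrating by parts, we find
$$q=-\sum_i\bar\sigma_i\beta_i\,\mathbf a(\nabla h_i)+O\Big((1+\varphi)\sqrt{\alpha'}+\alpha+\frac{\varphi}{1+|x'|}\Big),$$
where $\beta_i=\beta(x',h_i(x'))$ and $\bar\sigma_i=\int_{b_{i-1}^*}^{b_i^*}\sqrt{2(W-\bar P)^+}$. Since $|\bar P|\le\frac14W(t_i)+CS^{-1/2}$, we have $c\le\bar\sigma_i\le C$. Thus
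\begin{equation}\label{FLUX}
\Big\langle\Big|q+\sum_i\bar\sigma_i\beta_i\,\mathbf a(\nabla h_i)\Big|\Big\rangle_s\le Cs^{-1/5}.
\end{equation}

\smallskip
\emph{Step 4: summation over the scales.} Let $s$ run through the numbers $2^{-j}S\ge1$. Set
$$p_s=\langle\nabla h\rangle_s,\qquad\omega_s=\sum_{l_i\le s}\big\langle|\nabla h_i-\langle\nabla h_i\rangle_s|^4\big\rangle_s^{1/4}.$$
The Sobolev--Poincar\'e inequality with exponent $4/3$ and H\"older's inequality give $\omega_s^2\le C\sum_{l_i\le s}\int_{D_s}(|x'|/s)^{1/2}|D^2h_i|^2$. So, by \eqref{UNIT},
\begin{equation}\label{TRIV}
\sum_s\omega_s^2\le CI,\qquad|p_s-p_{s/2}|\le C\sqrt I.
\end{equation}
At the smallest scale we also have $|p_s-\nabla h(0)|\le C\sqrt I$.

At most $C\log T$ scales satisfy $s\le TL$ or lie in some $[l_i/T,Tl_i]$. For these we use \eqref{TRIV}. The other scales form at most $m$ ranges. On each range the set $\mathcal I=\{i:\ l_i<s/T\}$ is fixed; let $l=\max_{\mathcal I}l_i$. In $D_s$ we have $\beta_i=0$ for $i\notin\mathcal I$, and $\beta_i=1$ outside $D_{2l}$ for $i\in\mathcal I$.

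For $i\in\mathcal I$ the function $h_i-h$ has a sign. So Morrey's inequality gives
\begin{equation}\label{PAR}
|\langle\nabla h_i\rangle_s-p_s|\le C(\omega_s+l/s).
\end{equation}
Let $\bar h$ be the average of the $h_i$, $i\in\mathcal I$, with weights $\bar\sigma_i$, and let $\bar\sigma$ be the sum of these weights. Expanding $\mathbf a$ at $p_s$ in \eqref{FLUX}, we get
\begin{equation}\label{LIN}
\big\langle\big|q/\bar\sigma+\mathbf a(p_s)+D\mathbf a(p_s)(\nabla\bar h-p_s)\big|\big\rangle_s\le C\big(\omega_s^2+l/s+s^{-1/5}\big).
\end{equation}

For $|p|\le2\varepsilon$, choose $k_p\in C_0^\infty(D_{1/2})$ of integral $1$, smooth in $p$, and depending on $x'$ only through $D\mathbf a(p)^{-1}x'\cdot x'$. Let $k_{p,s}=s^{-2}k_p(\cdot/s)$. Solving a radial equation, we can write
$$k_{p,s}-k_{p,s/2}=\div\big(D\mathbf a(p)\nabla\zeta\big),$$
with $\zeta\in C_0^\infty(D_s)$ and $s|\nabla\zeta|+s^2|D^2\zeta|\le C$. Hence
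$$\int(k_{p,s}-k_{p,s/2})\,\partial_j\bar h=\int D\mathbf a(p)\nabla\bar h\cdot\nabla\partial_j\zeta.$$
We take $p=p_s$ and estimate the right-hand side by \eqref{LIN}, \eqref{BAL} and \eqref{CHI}. Replacing $k_{p_s,s/2}$ with $k_{p_{s/2},s/2}$ causes an error of at most $C\omega_s^2$. So the vectors $\bar p_s=\int k_{p_s,s}\nabla\bar h$ satisfy
$$|\bar p_s-\bar p_{s/2}|\le C\Big(\omega_s^2+\frac ls+s^{-1/5}+\frac1s\int_{D_s}|\Pi|\Big).$$
By \eqref{HAR} and \eqref{TRIV}, the sum over the range is at most $C(\sqrt I+T^{-1/5})$. At the ends of the range, $|\bar p_s-p_s|\le C(\sqrt I+1/T)$ by \eqref{PAR}. This proves \eqref{DRIFT}.
\end{proof}

Next we show that two sheets of a block cannot branch off from each other.

\begin{lemma}\label{NOB}
Consider a sequence of configurations as above, with $R\to\infty$. If $\inf_{D_{R/100}}|h_i-h|=o(R)$, then $\sup_{D_{R/100}}|h_i-h|=o(R)$.
\end{lemma}

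\begin{proof}
Along a subsequence, the functions $h_i(R\,\cdot)/R$ converge uniformly to ordered functions $v_i$. Let $v$ be the limit of $h(R\,\cdot)/R$. It suffices to show that $\{v_i=v\}\cap D_{1/50}$ is open.

Fix a point of $D_{1/50}$. After shifting the indices, let $v_1\le\dots\le v_j$ be the limits which agree with $v$ there. We work in a small disc $U$ around this point, in which the other limits stay away from them. By \eqref{UNIT} and \eqref{LOG}, the convergence to $v_1,\dots,v_j$ is weak in $W^{2,2}(U)$. Write $\mathcal Mv=\div\mathbf a(\nabla v)$.

Let $x_0'\in U$ and $i<j$ satisfy $v_1(x_0')=v_i(x_0')<v_{i+1}(x_0')$. We claim that
\begin{equation}\label{SUB}
\sigma_1\mathcal Mv_1+\dots+\sigma_i\mathcal Mv_i\ge0\qquad\mbox{near }x_0'.
\end{equation}
Over $RU'$, with $U'$ a small disc around $x_0'$, choose $\beta=\beta_0(x_3/R)$ equal to $1$ near the sheets $h_1,\dots,h_i$. We take its support small, so that it vanishes near the other sheets of the block. Constants may now depend on these choices.

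By \eqref{1D}, we can let $\ell\to\infty$ so slowly that, within distance $10\ell$ of each sheet, $|\nu\mp e|<\frac14$ and $u$ lies strictly between the two corresponding wells. Let $\mathcal T=E\cap B_{R/16}\cap\{\dist(\cdot,\Sigma)\ge\ell\}$. By Lemma \ref{CELL},
\begin{equation}\label{DEEP}
\int_{\mathcal T}\rho\A+\frac{\rho^2}R=o(R).
\end{equation}
Since $\nabla\chi$ is supported in $\mathcal T$, the right-hand side of \eqref{BAL} is $o(R)$ in $L^1(RU')$. By \eqref{1D} and \eqref{DEEP}, $q(R\,\cdot)$ converges in $L^1(U')$ to $-\sum_{n\le i}\sigma_n\mathbf a(\nabla v_n)$. So \eqref{SUB} will follow from $\int_{RU'}\Pi^+=o(R)$.

On each vertical line, choose a point $x^+$ between $h_i$ and $h_{i+1}$ where $u=b_i$. Then $x^+\in\mathcal T$ and $P(x^+)\le0$.

Let $J$ be the segment of the same line which starts at height $h_1-2\ell$ and goes down. It stops when it has length $cR$, or when it is at vertical distance $2\ell$ from the next sheet. For small $c$, that sheet is a downward one. So either $J$ has length $cR$, or $\nu$ is nearly reversed between its ends. In both cases, a minimum point $x^-$ of $\rho$ on $J$ satisfies
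$$\rho^2(x^-)\le C\int_J\rho\A+\frac{\rho^2}R.$$
Moreover, $W(u(x^-))^-$ is at most the integral of $|\partial_3(W(u)^-)|$ between $x^-$ and the sheet $h_1$. By \eqref{DEEP}, Lemma \ref{TAIL}(ii) and \eqref{1D}, the negative part of $P(x^-)$ is thus $o(R)$ in $L^1(RU')$.

Finally, outside $\mathcal T$ the function $\chi$ agrees with the characteristic function of the segment $[x^-,x^+]$. By \eqref{DP} and \eqref{DEEP}, $\Pi=P(x^+)-P(x^-)$ up to an error that is $o(R)$ in $L^1$. This proves \eqref{SUB}.

The second derivatives of two $W^{2,2}$ functions agree almost everywhere on their coincidence set. So \eqref{SUB} gives $\mathcal Mv_1\ge0$ almost everywhere in $U\cap\{v_1<v_j\}$. Symmetrically, $\mathcal Mv_j\le0$ there. Hence $\mathcal Mv_j\le\mathcal Mv_1$ in $U$, and the strong maximum principle gives $v_1\equiv v_j$ in $U$.
\end{proof}

\section{A useful cutoff}\label{S5}

Let $K$ be large, and let $r\ge0$ be a function with Lipschitz constant at most $K^{-2}$. We call $x$ \emph{admissible} if $r(x)\ge K$, the ball $B_{Kr(x)}(x)$ lies in $\CC$, and all points of $\Sigma$ in this ball are $Kr(x)$-regular. We consider two situations, in both of which $\Lambda\ge100s_0$.
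\begin{itemize}
\item[(I)] The function $r$ is constant, $y\in\Sigma$, and all points of $B_\Lambda(y)$ are admissible. We set $s_0=K^2r$, $Y=\{y\}$, $\Omega_0=\emptyset$ and $\EE=\Lambda^3r^{-4}$.
\item[(II)] We have $r=c_1\DD$, where $\DD$ is the distance from a set of $N$ points, and all points with $s_0/4\le\DD\le\Lambda$ are admissible. We let $Y$ be a maximal $1$-separated subset of $\Sigma\cap\{s_0/2\le\DD\le3s_0\}$. We set $\Omega_0=\{\DD<s_0\}$ and $\EE=N/(c_1^4s_0)$.
\end{itemize}
In both cases, the integral of $r^{-4}$ over the admissible region just described is at most $C\EE$.

Within distance $1000r$ of an admissible point, the sheets, cells and blocks do not depend on the nearby point of $\Sigma$ used to define them. Two admissible points of $\Sigma$ are \emph{linked} if they are within distance $30r$ of each other and lie in the same block. A \emph{chain} is a finite sequence of successively linked points. Its length is that of the corresponding polygon.

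Let $d(z)$ be the infimum of the lengths of the chains from $z$ to $Y$. Note that $r\le CK^{-2}(s_0+d)$. We set
$$V(s)=\mbox{area of }\{z\in\Sigma\setminus\Omega_0:\ d(z)<s\}.$$

For $x$ within distance $r$ of a block $\BB$, let
$$d_\BB(x)=\min\big\{d(z)+\tfrac54|x-z|:\ z\in\BB,\ |z-x|\le12r\big\}.$$
Since $d$ is $1$-Lipschitz on linked pairs, the minimum is attained within distance $9r$ of $x$. Hence $|\nabla d_\BB|\le\frac54$, and $d_\BB=d$ on $\BB$. We also define
$$H(x)=\sup_z\,\min\Big\{1,\Big(2-20|\nu(x)-\nu(z)|-\frac{8|x-z|}{r(x)}\Big)^+\Big\}.$$
Here $z$ ranges over the blocks of the cells containing $x$, and $H=0$ if there is no such $z$. When $x$ crosses the boundary of a cell, the terms coming from its block vanish. So $|\nabla H|\le C(|\nabla\nu|+1/r)$. Moreover $H=1$ on the core.

Let $\GG=\{\rho>0,\ H>0\}\setminus\Omega_0$. At a point of $\GG$ exactly one block $\BB$ contributes to $H$, and we put $\tilde d=d_\BB$ there. On $\Omega_0$ we put $\tilde d=0$.

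\begin{lemma}\label{CUT}
Let $G$ be a nonincreasing Lipschitz function, with $G=1$ on $[0,s_0]$, $G=0$ on $[\Lambda/10,\infty]$ and $|G'(t)|\le2/t$. Then
\begin{equation}\label{MAIN}
\frac{99}{100}\int_{\GG\cup\Omega_0}\A^2G(\tilde d)^4\le\frac{25}4\int_\GG\rho^2G(\tilde d)^2G'(\tilde d)^2+C\EE.
\end{equation}
\end{lemma}

\begin{proof}
We treat case (II). Case (I) is the same, with $a_0=0$ below. Cover $\{2s_0\le\DD\le\Lambda/2\}$ by balls $B_{r(x_j)}(x_j)$, $j\ge1$, with bounded overlap. Choose functions $a_j\ge0$ supported in these balls, and a function $a_0\ge0$ equal to $1$ on $\{\DD\le\frac32s_0\}$ and to $0$ on $\{\DD\ge\frac52s_0\}$. We can arrange that $|\nabla a_j|\le C/r$ and $\sum_{j\ge0}a_j^4=1$ on $\{\DD\le\Lambda/2\}$.

We define a finite family of triples $(\gamma,\mu,\eta)$. The first one is $(1,1,a_0^2)$. For each $j\ge1$ such that $B_{3r(x_j)}(x_j)$ meets $\Sigma$, take the cells defined by one point of this intersection. Each cell $E$, with direction $\pm e$ and nonempty block $\BB$, gives the triple
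$$\big(\gamma_{\pm e},\ \mu_{\pm e},\ 1_E\,(a_j\beta_\BB G(d_\BB))^2\big),\qquad\beta_\BB=\min\big\{1,(2-2\dist(\cdot,\BB)/r)^+\big\}.$$
For every triple, $|\nabla\sqrt\eta|\le C/r$ where $\gamma\ne0$.

Let $\zeta$ be the vector with components $\rho\gamma\eta$. We sum \eqref{ONE} over the family and use $Q(|\zeta|)\ge0$. This gives
\begin{equation}\label{SUM}
\sum\int\mu\A^2\eta^2\le\int\Gamma,\qquad\Gamma:=\sum\rho^2\gamma^2|\nabla\eta|^2-\big(|\nabla\zeta|^2-\big|\nabla|\zeta|\big|^2\big).
\end{equation}

On $\Omega_0$ only the first triple is present, and $\Gamma=0$. Near a point of $\GG$, all nonzero components of $\zeta$ have $\gamma=\mu=1$. Apart from the first one, they all come from the block defining $\tilde d$, and $\beta_\BB=1$. Also, $G(\tilde d)=1$ where $a_0\ne0$. Hence on $\GG$ the derivatives of the partition of unity cancel:
$$\sum\mu\eta^2=G(\tilde d)^4,\qquad\Gamma=\rho^2|\nabla G(\tilde d)^2|^2\le\frac{25}4\rho^2G(\tilde d)^2G'(\tilde d)^2.$$

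At the remaining points $\rho H=0$, and $\Gamma\le C\sum\rho^2\gamma^2\eta/r^2$. For each triple we apply Lemma \ref{TAIL}(iii) to $w=\gamma(1-H)\sqrt\eta/r$, with $A_1=Cr^{-2}$ and $A_2=C\sqrt\eta/r$. Since $\gamma^2\le4\mu$,
$$\int\rho^2w^2\le C\int_{\{w\ne0\}}r^{-4}+r^{-2}\gamma\eta\A\le\vartheta\int\mu\A^2\eta^2+\frac C\vartheta\int_{\{w\ne0\}}r^{-4}$$
for every $\vartheta\in(0,1)$. For the first triple, we cut $w$ off in $\{s_0\le\DD\le\frac32s_0\}$, where $\nabla\eta=0$. In components with $m=0$ we use Lemma \ref{TAIL}(i) instead, on balls of radius $r$.

The sets $\{w\ne0\}$ have bounded overlap, because a point lies in at most two cells for each $j$. Taking $\vartheta$ small, we deduce \eqref{MAIN} from \eqref{SUM}.
\end{proof}

For $s_0\le s\le\Lambda/10$ and $0\le\ell\le K$, we have
\begin{equation}\label{VOL}
\int_{\GG\cap\{s_0\le\tilde d<s\}\cap\{\dist(\cdot,\Sigma)\ge\ell\}}\rho^2\le\frac{C\,V(2s)}{1+\ell}.
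\end{equation}
Indeed, each point of the domain of integration is within $r/4$ of a point $z$ of its block. Take a maximal disjoint family of intrinsic discs of radius $r$ centered at such points $z$. Each disc has area at least $r^2$ and is counted in $V(2s)$. The domain is covered by the parts of the corresponding cells within distance $10r$ of the centers. So \eqref{VOL} follows from \eqref{MASS}.

We can now state the form of parabolicity that we need.

\begin{lemma}\label{PARA}
Let $T$ be large, $s_1\ge s_0$ and $Ts_1\le\Lambda/10$. Suppose that $V(s)\le As^2\log(s/s_1)$ for $2s_1\le s\le Ts_1$. Then
$$\int_{(\GG\cup\Omega_0)\cap\{\tilde d\le s_1\}}\A^2\le\frac{CA}{\log\log T}+C\EE.$$
\end{lemma}

\begin{proof}
In \eqref{MAIN} take $G(t)=1-\log\log(t/s_1)/\log\log(T/8)$ where this lies in $[0,1]$, extended by $1$ and $0$. By \eqref{VOL}, the region where $\tilde d\sim2^js_1$ contributes at most $CA\,j^{-1}(\log\log T)^{-2}$. We sum over $1\le j\le C\log T$.
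\end{proof}

\section{Area growth}\label{S6}

\begin{lemma}\label{POG}
Let $y_1,\dots,y_n$ be points of a $C^3$ surface in $\R^3$, and let $\alpha_j\ge0$. Put $\mathsf d=\min_j(\alpha_j+\dist(\cdot,y_j))$, where the distance is intrinsic. Let $\mathcal S$ be a measurable union of geodesic segments, each starting at some $y_j$ and realizing $\mathsf d$. If $F\in C^2$ is nonnegative, nonincreasing and convex, then
$$\int_{\mathcal S}F''(\mathsf d)\le2\pi nF(0)+\frac12\int_{\mathcal S}|\II|^2F(\mathsf d).$$
\end{lemma}

\begin{proof}
We discard superfluous points $y_j$, extending the segments backwards if necessary; this changes $\mathcal S$ by a null set. Polar coordinates at the remaining points then parametrize $\mathcal S$ injectively, up to a null set.

Along a segment, the Jacobian satisfies $J(0)=0$, $J'(0)=1$ and $J''\le\frac12|\II|^2J$. Let $\bar J$ have the same initial data, with $\bar J''=\frac12|\II|^2J$. Then $\bar J\ge J$ and $\bar J'\ge0$. With $F$ evaluated at $\alpha_j+t$,
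$$\int F''J\le\int F''\bar J=\big[F'\bar J-F\bar J'\big]+\int F\bar J''\le F(0)+\frac12\int|\II|^2FJ.$$
We integrate over the directions and sum over $j$.
\end{proof}

To use this lemma we must compare $d$ with an intrinsic distance. We call $z\in\Sigma$ a \emph{fork} if some sheet of its block is at distance between $10r$ and $100r$ from $z$.

\begin{lemma}\label{SHA}
Let $z_0,\dots,z_n$ be a chain in $B_{\Lambda/2}(y)$ in case {\rm(I)}, or in $\{s_0/2\le\DD\le\Lambda/2\}$ in case {\rm(II)}. Let $\bar r=\max r(z_j)$. Then there are an index $i$ and a point $w\in\Sigma$, joined to $z_i$ by a chain of length at most $C\bar r$, such that
$$\dist_\Sigma(z_0,w)\le(1+o(1))\sum_{j<i}|z_{j+1}-z_j|+C\sqrt K\,\bar r\qquad\mbox{as }K\to\infty.$$
Moreover, either $w$ is a fork, or $i=n$ and $w$ is linked to $z_n$.
\end{lemma}

\begin{proof}
Let $w_0=z_0$, and let $w_{j+1}$ be a point nearest to $z_{j+1}$ on the sheet through $w_j$. Stop at the first $i$ with $|w_i-z_i|>20r$, or else at $i=n$, and put $w=w_i$. The points $w_j$ and $z_j$ lie in the same block, at distance at most $51r$. If $|w_i-z_i|>20r$, then $w_i$ is a fork, because the sheets have slope at most $2\varepsilon$.

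Divide the chain into pieces of length about $\sqrt K\,r$, and one shorter piece. Along a piece, the $w_j$ stay on one sheet. By Lemma \ref{C1}, its normal varies by $o(1)$ there. So the intrinsic distance between the first and the last $w_j$ of the piece is at most $1+o(1)$ times its length, plus $Cr$. We sum over the pieces.
\end{proof}

Let $n(s)$ be $\#Y$ plus the least number of intrinsic discs of radius $r$ needed to cover the forks in $\{d<s\}$. In case (II) we count only the forks with $\DD\ge s_0/3$.

\begin{lemma}\label{GRO}
For every $\theta>0$ there is $K_\theta$ such that, if $K\ge K_\theta$ and $K_\theta s_0\le s\le\Lambda/100$, then
$$V(s)\le\theta\,V(10s)+Cs^2\big(n(10s)+\EE\big).$$
The constant $C$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $K\to\infty$ and $s/s_0\to\infty$. Let $S=2s$ and
$$U=\int_{\Sigma\setminus\Omega_0}\sigma\,\big((1-d/S)^+\big)^2\ge c\,V(s),$$
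where $\sigma=\sigma_i$ on the level $t_i$.

Choose at most $Cn(10s)$ points $y_j\in\Sigma$, including those of $Y$, with this property: every fork counted in $n(10s)$, and every point linked to a point of $Y$, is within intrinsic distance $2r$ of some $y_j$. Let $\alpha_j=d(y_j)$. We apply Lemma \ref{SHA} to almost minimizing chains, and find
\begin{equation}\label{DIS}
\min_j\big(\alpha_j+\dist_\Sigma(z,y_j)\big)\le d(z)+o(1)S\qquad\mbox{on }\{d<S\}\setminus\Omega_0.
\end{equation}
On the other hand, $d$ is $1$-Lipschitz along admissible paths in $\Sigma$.

Fix compact intervals $T_i\subset(b_{i-1},b_i)$ with $\int_{T_i}\sqrt{2W}\ge0.99\,\sigma_i$, and let $t\in T_i$. By \eqref{1D}, the level set $\{u=t\}$ contains a normal graph $\Sigma_t$, of bounded height, over the admissible part of $\Sigma\cap\{u=t_i\}$. The graph map is $(1+o(1))$-bi-Lipschitz. Moreover $\Sigma_t\subset\GG\cup\Omega_0$, and $\rho\ge0.99\sqrt{2W(t)}$ on $\Sigma_t$.

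Define $\mathsf d$ on $\Sigma_t$ as in Lemma \ref{POG}, using the images of the $y_j$. Let $\mathcal S$ be the union of the segments that realize $\mathsf d$ and end above $\{d<S\}\setminus\Omega_0$. These segments exist. Indeed, almost minimizing paths are too short to reach the outer boundary of the admissible region. In case (II) they enter $\Omega_0$ only to a bounded depth, by the choice of $Y$.

By \eqref{DIS} and the remark following it, there is $\vartheta=o(1)$, with $\vartheta S\ge s_0$, such that
$$\mathsf d\le d+\vartheta S\quad\mbox{above }\{d<S\}\setminus\Omega_0,\qquad\tilde d\le\mathsf d+\vartheta S\quad\mbox{on }\mathcal S.$$
Take $G(t)=\min\{1,(1+\vartheta-t/S)^+\}$ and $F(t)=((1-t/S)^+)^4$. Then $G(\tilde d)^4\ge F(\mathsf d)$ on $\mathcal S$. Lemma \ref{POG} gives
$$\int_{\Sigma_t}|\II|^2G(\tilde d)^4\ge\frac{24}{S^2}\int_{\mathcal S}\big((1-\mathsf d/S)^+\big)^2-Cn(10s).$$
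By the coarea formula, the left-hand side of \eqref{MAIN} is therefore at least
$$S^{-2}\big(20\,U-o(1)V(10s)\big)-Cn(10s).$$

To bound the right-hand side, let $\ell\to\infty$ slowly. We use \eqref{1D} within distance $\ell$ of $\Sigma$, and \eqref{VOL} farther away. The right-hand side of \eqref{MAIN} is then at most
$$S^{-2}\big(7\,U+o(1)V(10s)\big)+C\EE.$$
Comparing the two bounds proves the lemma.
\end{proof}

\section{Regularity away from the bad set}\label{S7}

\begin{lemma}\label{REG}
There are $\delta\in(0,\delta_0)$ and $c_0>0$ with the following property. If $y\in\Sigma$, $R\ge1$ and $B_R(y)\cap X_\delta=\emptyset$, then $y$ is $c_0R$-regular.
\end{lemma}

\begin{proof}
Let $\mathsf R(y)$ be the supremum of the radii at which $y$ is regular. Suppose that the claim fails for $\delta=c_0=1/k$, for all large $k$.

Start from a counterexample $y$. Whenever possible, move to a point of $\Sigma$ within distance $k\mathsf R/4$ at which $\mathsf R$ is less than half as large. The process stays in $B_{R/2}(y)$, where $\mathsf R$ is bounded below, so it stops. We obtain $y_k\in\Sigma\setminus X_{1/k}$ and $R_k=\mathsf R(y_k)<\infty$ such that
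$$B_{kR_k/4}(y_k)\subset\CC,\qquad\mathsf R\ge R_k/2\quad\mbox{on }\Sigma\cap B_{kR_k/4}(y_k).$$
By \eqref{CPT}, $R_k\to\infty$.

Let $z_k\in\Sigma\cap B_{2R_k}(y_k)$, and let $\Sigma_k(t)$ be the intrinsic ball of center $z_k$ and radius $tR_k$. We claim that, for every $t$,
\begin{equation}\label{ZERO}
\int_{\Sigma_k(t)}|\nabla\nu|^2\to0.
\end{equation}
In proving this we may pass to subsequences.

Fix a large $T\ge2t$. The ball $\Sigma_k(30T^2)$ is covered by $C(T)$ intrinsic discs of radius $R_k/1000$. We may assume that, at each of their centers, the distances to the other sheets of the block, divided by $R_k$, converge. By Lemma \ref{NOB}, on each disc each of these distances is either uniformly $o(R_k)$, or bounded below by a fixed multiple of $R_k$.

So we can choose $r_k=o(R_k)$, with $r_k\ge R_k^{9/10}$, such that at every point of $\Sigma_k(30T^2)$,
\begin{equation}\label{GAP}
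\mbox{each sheet of the block is at distance $o(r_k)$ or at least $c'R_k$.}
\end{equation}
Here $c'>0$ does not depend on $k$.

We are in situation (I), with center $z_k$ and with
$$r=r_k,\qquad K=(R_k/r_k)^{1/4},\qquad\Lambda=100T^2R_k.$$
Thus $K\to\infty$, $s_0=o(R_k)$ and $\EE\to0$.

By \eqref{GAP}, there is no fork in $\Sigma_k(30T^2)$. We apply Lemma \ref{SHA} to chains starting at $z_k$. It shows that every point with $d<10T^2R_k$ is linked to a point of $\Sigma_k(30T^2)$. By \eqref{GAP} again, no such point is a fork. Hence
$$n(10T^2R_k)=1,\qquad V(10T^2R_k)\le C(T)R_k^2.$$
We use Lemma \ref{GRO} with $\theta=1/C(T)$. For large $k$ it gives $V(s)\le Cs^2$ for $R_k\le s\le T^2R_k$, with $C$ independent of $T$. By Lemma \ref{PARA} with $s_1=TR_k$, and by \eqref{UNIT}, the upper limit in \eqref{ZERO} is at most $C/\log\log T$. Since $T$ is arbitrary, \eqref{ZERO} follows.

By Lemma \ref{C1}, the normals of $\Sigma_k(t)$ are equicontinuous at the scale $R_k$. So \eqref{ZERO} and Poincar\'e's inequality show that their oscillation tends to $0$. After rescaling by $R_k$, the intrinsic balls around $y_k$ and $z_k$ thus subconverge, locally in $C^1$, to two planes. These planes are parallel, because $\Sigma$ is embedded.

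Hence $|\nu(z_k)\times\nu(y_k)|\to0$ for every choice of $z_k$. This means that $y_k$ is $2R_k$-regular for large $k$, a contradiction.
\end{proof}

We fix this $\delta$, and a maximal $1$-separated subset $Z$ of $X_\delta$. The next lemma and its proof are adapted from \cite{CFFS,CFFFS}.

\begin{lemma}\label{CLU}
Suppose that $Z\ne\emptyset$. For every $\Lambda\ge1$ there is a finite nonempty set $Z_0\subset Z$ with $\dist(Z_0,Z\setminus Z_0)\ge4\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{GF} and the bound on $\rho$, we have $\#(Z\cap B_t(z))\le Ct$ for $t\ge1$. If the claim fails, every $z\in Z$ is joined to arbitrarily distant points by steps in $Z$ shorter than $4\Lambda$. So $\#(Z\cap B_t(z))\ge ct$, with constants now depending on $\Lambda$.

Let $Z_R=Z\cap B_R(z)$ and $1\le t\le R$. By these two bounds, a $t$-separated subset of $Z_R$ has at most $CR/t$ points. Hence $\{\dist(\cdot,Z_R)<t\}$ has volume at most $CRt^2$. We use in \eqref{GF} the logarithmic cutoff of $\dist(\cdot,Z_R)$ between $1$ and $R$. This gives $cR\le CR/\log R$, which is false for large $R$.
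\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{S8}

We begin with Theorem \ref{T2}. We first show that $X_\delta$ is empty.

Suppose not. Let $\theta=10^{-4}$, take $K\ge K_\theta$ large, and let $c_1=\min\{K^{-2},c_0/(4K)\}$. The numbers $s_0\ge4K/c_1$, $T$ and $\Lambda$ will be chosen large, in this order. Take $Z_0$ from Lemma \ref{CLU}, and let $N=\#Z_0$ and $\DD=\dist(\cdot,Z_0)$.

On $\{\DD\le\Lambda\}$ we have $\dist(\cdot,X_\delta)\ge\DD-1$. So, by Lemma \ref{REG}, we are in situation (II). Below, $C'$ may depend on $s_0$, but not on $N$, $T$ or $\Lambda$.

The forks in a ball of radius $r$ lie on a bounded number of sheets. Indeed, the block of a fork has two consecutive sheets, within distance $200r$, separated by a gap of height at least $5r/m$. There is room for only boundedly many such gaps. Therefore, for $s_0\le s\le\Lambda/10$,
$$n(s)\le C'N+C\int_{\{s_0/4\le\DD\le5s\}}r^{-3}\le C'N\log s.$$
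Also $V(s)\le CNs^3$, because $\Sigma$ has bounded area in each unit ball.

Let $s_1=Ks_0$ and $\Lambda\ge10^4(Ts_1)^2$. Given $s\in[s_1,Ts_1]$, we iterate Lemma \ref{GRO} exactly $j$ times, where $10^{j-1}<s\le10^j$. We get
$$V(s)\le10^{-4j}\,CN(10^js)^3+C'N\sum_{i<j}10^{-4i}(10^is)^2\log(10^{i+1}s)\le C'Ns^2\log s.$$
Now Lemma \ref{PARA} applies with $A=C'N$. The unit balls centered on $Z_0$ lie in $\Omega_0$ and have bounded overlap. Hence
$$c\,\delta N\le\int_{\Omega_0}\A^2\le\frac{C'N}{\log\log T}+\frac{CN}{c_1^4s_0}.$$
Choosing first $s_0$ and then $T$ large, we reach a contradiction.

Thus $X_\delta=\emptyset$ and $\CC=\R^3$. If $\Sigma\ne\emptyset$, Lemma \ref{REG} shows that each of its points is $R$-regular for every $R$. Letting $R\to\infty$ in \eqref{1D}, we get $u\in\OO$.

If $\Sigma=\emptyset$, then $u$ stays within $\tau$ of one well. By Lemma \ref{TAIL}(i) and \eqref{GF}, $\A\equiv0$. So $u\in\OO$ by \eqref{CPT}. This proves Theorem \ref{T2}.

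If $f$ is analytic and not identically zero, its zeros are isolated. At a zero $b$ of order $k\ge2$, the quotient in \eqref{HYP} tends to $k$. So Theorem \ref{T2} applies. If $f\equiv0$, then $u$ is constant by Liouville's theorem. This proves Theorem \ref{T1}.

Finally, a manifold as in Theorem \ref{T3} is flat, so its universal cover is $\R^3$. Stability is equivalent to the existence of a positive supersolution of the linearized equation; see \cite{FCS}, or take the first eigenfunction if $M$ is compact. Hence the lift of $u$ to $\R^3$ is stable. By Theorem \ref{T1} or \ref{T2} its level sets are planes, which proves Theorem \ref{T3}.

\end{document}
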